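\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\HL}{\mathsf{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\act}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Div}{div}

\title[Stochastic continuity equations without regularity]
{Stochastic continuity equations on Riemannian manifolds
without regularity of the velocity field}
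\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the continuity equation with Stratonovich transport noise on a
closed Riemannian manifold of dimension $d$, for any smooth noise vector
fields that span the tangent spaces. We prove that weak $L^2$ solutions are
unique whenever the velocity $u$ belongs to $L^2_tL^4_x$. Nothing is assumed
about the derivatives of $u$. The exponent $2$ cannot be lowered if $d\ge2$,
and the exponent $4$ cannot be lowered if $d\ge4$. Solutions exist if the
negative part of $\Div u$ is in $L^p_{t,x}$ with $p>1+d/2$, and may fail to
exist if $p=1+d/2$. For an arbitrary Borel field $u$, we show that the
stochastic characteristics are pathwise unique, from every initial point,
among those along which $u$ is square integrable in time. The uniqueness
proofs rest on a multiscale version of Zvonkin's change of variables.
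\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction and main results}

The transport of a density $\rho$ by a velocity field $u$ is described by the
continuity equation
$$
\partial_t\rho+\Div(\rho u)=0 .
$$
For rough $u$ the reference result is that of DiPerna and Lions \cite{DL},
extended to $BV$ fields by Ambrosio \cite{Amb}. Solutions in $L^\infty_tL^r_x$
are unique if $|\nabla u|\in L^1_tL^{r'}_x$, where $1/r+1/r'=1$, and $\Div u$
is bounded. We show in this paper that non-degenerate transport noise allows
one to replace $|\nabla u|$ by $|u|^2$, and that uniqueness then requires no
information on the divergence.

Regularization by transport noise was established by Flandoli, Gubinelli, and
Priola \cite{FGP}; see also \cite{AF}. On $\R^d$, the theory for fields without
derivatives is built around the Ladyzhenskaya--Prodi--Serrin condition
\begin{equation}\label{eq:LPS}
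u\in L^q_tL^p_x,\qquad d/p+2/q\le1 .
\end{equation}
Beck, Flandoli, Gubinelli, and Maurelli \cite{BFGM} proved uniqueness for the
stochastic continuity equation in this range, with a restriction at the
endpoint $p=d$; see also \cite{NO,KSS}. The strong solvability of the
associated stochastic differential equation (SDE) was proved by Zvonkin
\cite{Zv} and Veretennikov \cite{Ver} for bounded drifts, by Krylov and
R\"ockner \cite{KR} under strict inequality in \eqref{eq:LPS}, and by R\"ockner
and Zhao \cite{RZ} in the critical case. It has since been extended to drifts
with small Morrey norm or small form bound \cite{KM,Kry,LZ}. For general
supercritical drifts, the results on pathwise uniqueness known to us assume
Sobolev or $BV$ regularity and hold for almost every initial point, see for
instance \cite{Zhao}. There are also obstructions. Hess-Childs and Rowan
\cite{HCR} and Luo and Zhao \cite{LZ} found divergence-free drifts whose weak
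solution is unique in law but not strong; in \cite{LZ} the drift belongs to
$L^\infty_tL^d_x$.

On a closed Riemannian manifold, Galimberti and Karlsen \cite{GK} proved
well-posedness in the class of weak $L^2$ solutions, building on their
renormalization theorem \cite{GKren}. They use noise vector fields constructed
from the metric, and they assume
\begin{equation}\label{eq:GK}
u\in L^1_tW^{1,2}_x,\qquad u\in L^\infty_{t,x},\qquad
\Div_hu\in L^p_{t,x}\quad\text{for some }p>d+2 .
\end{equation}

We work in the same setting. Let $(M,h)$ be a smooth, closed, connected
Riemannian manifold of dimension $d\ge1$, and let $W^1,\dots,W^N$ be independent
Brownian motions with respect to a filtration $\{\F_t\}$ satisfying the usual
conditions. The equation is
\begin{equation}\label{eq:target}
d\rho+\Div_h(\rho u)\,dt+\sum_{i=1}^N\Div_h(\rho a_i)\circ dW^i=0
\quad\text{in }[0,T]\times M,
\end{equation}
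where $u$ is a deterministic, time-dependent Borel vector field. Throughout the
paper the vector fields $a_i$ are smooth and
\begin{equation}\label{eq:span}
a_1(x),\dots,a_N(x)\ \text{span}\ T_xM\quad\text{for every }x\in M .
\end{equation}
The fields used in \cite{GK} have this property. Vector fields act on functions
as derivations, and densities are identified with measures through $dV_h$.

\begin{definition}[weak solution, It\^o formulation]\label{def:weak}
Let $\rho_0$ be a finite signed measure on $M$. A weak solution of
\eqref{eq:target} with datum $\rho_0$ is a progressively measurable process
$\rho$, with values in the finite signed measures, such that
$\int_0^T\bigl(|\rho(t)|(M)^2+\int_M|u|\,d|\rho(t)|\bigr)dt<\infty$ a.s.\ and,
for each $\psi\in C^\infty(M)$ and a.e.\ $(\omega,t)$,
\begin{equation}\label{eq:weak}
\act{\rho(t)}{\psi}=\act{\rho_0}{\psi}
+\int_0^t\Bigl\langle\rho,u\psi+\frac12\sum_ia_ia_i\psi\Bigr\rangle ds
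+\sum_i\int_0^t\act{\rho}{a_i\psi}\,dW^i .
\end{equation}
It is a weak $L^2$ solution if
$\rho\in L^\infty([0,T];L^2(\Omega\times M))$.
\end{definition}

Solutions that agree for a.e.\ $(\omega,t)$ are identified. Up to the choice of
a version, the weak $L^2$ solutions are those of \cite{GK}. Our main result is
the following.

\begin{theorem}[well-posedness]\label{thm:main}
Suppose that $u\in L^2([0,T];L^4(M))$. Then \eqref{eq:target} has at most one
weak $L^2$ solution for each $\rho_0\in L^2(M)$.

Suppose in addition that $u=u_1+u_2$ and that, for some function $\Gamma\ge0$,
\begin{equation}\label{eq:div}
\Div_hu_2\ge-\Gamma\ \text{ in }\mathcal D',\qquad
|u_1|^2+\Gamma\in L^p([0,T]\times M),\quad p>1+\frac d2 .
\end{equation}
Then the solution exists, it is adapted to the filtration of $W$, and
\begin{equation}\label{eq:L2}
\norm{\rho}_{L^\infty([0,T];L^2(\Omega\times M))}\le C\norm{\rho_0}_{L^2(M)} .
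\end{equation}
\end{theorem}

With $u_2=0$ the theorem applies to every bounded measurable field, so the first
and third assumptions in \eqref{eq:GK} can both be dropped. With $u_1=0$ it
applies to unbounded fields, and it halves the exponent required of the
divergence. The class $L^2_tL^4_x$ is supercritical in every dimension, and as
far as we know the uniqueness assertion is new even for constant noise on a flat
torus. It is the case $r=2$ of the next result.

\begin{theorem}[uniqueness]\label{thm:unique}
Let $1<r\le\infty$ and $|u|^2\in L^1([0,T];L^{r'}(M))$. For each datum,
\eqref{eq:target} has at most one function-valued weak solution with
$\EE|\rho|\in L^\infty([0,T];L^r(M))$.
\end{theorem}

These exponents are the ones for which H\"older's inequality makes the kinetic
energy $\EE\iint|u|^2|\rho|$ finite. For nonnegative solutions, and for the
characteristics
\begin{equation}\label{eq:SDE}
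dX=u(t,X)\,dt+\sum_{i=1}^Na_i(X)\circ dW^i,
\end{equation}
finite energy is the only hypothesis needed. A continuous adapted process $X$
solves \eqref{eq:SDE} if \eqref{eq:weak} holds for $\rho(t)=\delta_{X_t}$.

\begin{theorem}[finite energy]\label{thm:energy}
Let $u$ be an arbitrary Borel vector field.
\begin{enumerate}
\item[(i)] Let $X$ and $Y$ solve \eqref{eq:SDE} up to a stopping time
$\tau\le T$, with the same Brownian motion and with $X_0=Y_0$. If
$$
\int_0^\tau\bigl(|u(t,X_t)|^2+|u(t,Y_t)|^2\bigr)dt<\infty\quad\text{a.s.},
$$
then $X=Y$ on $[0,\tau]$ a.s. Every weak solution of \eqref{eq:SDE} with
$\int_0^T|u(t,X_t)|^2dt<\infty$ a.s.\ is a strong solution. The same statements
hold for $dX=u(t,X)\,dt+dW$ in $\R^d$.
\item[(ii)] For each probability measure $\rho_0$, there is at most one weakly
continuous, probability-valued weak solution of \eqref{eq:target} with
$\EE\int_0^T\!\int_M|u|^2\,d\rho(t)\,dt<\infty$.
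\end{enumerate}
\end{theorem}

\begin{remark}
By (i), a weak solution in $\R^d$ constructed by Girsanov's theorem, for example
under Novikov's condition, is automatically strong. For another application,
let $u\in L^2([0,T]\times\T^d)$ be divergence-free and let the noise be
additive. The superposition principle \cite{Tre} gives a weak solution with
uniform marginals. Its energy is finite, so it is strong. The weak solutions in
the counterexamples of \cite{HCR,LZ} must have infinite energy with positive
probability.

The power $2$ in (i) is optimal. For $0<\alpha<1/2$ and $u=\alpha x/t$, all the
processes $X_t=t^\alpha(\xi+\int_0^ts^{-\alpha}dW_s)$, $\xi\in\R^d$, are
solutions starting from $0$. They satisfy $\int_0^T|u(t,X_t)|^qdt<\infty$ for
$q<1/(1-\alpha)$.
\end{remark}

None of the three exponents in Theorem \ref{thm:main} can be improved in
general.

\begin{proposition}[sharpness]\label{prop:sharp}
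Let $M$ be the flat torus $\T^d$, $N=d$, and $a_i=\sqrt2\,\partial_i$. For
suitable $T$ the following hold.
\begin{enumerate}
\item[(a)] If $d\ge2$, there is a divergence-free field
$u\in\bigcap_{q<2}L^q_tL^\infty_x$ with a nonzero bounded weak solution starting
from $\rho_0=0$.
\item[(b)] If $d\ge4$ and $p<4$, there is a time-independent field $u\in L^p$,
whose divergence is bounded from below, with a nonzero weak $L^2$ solution
starting from $\rho_0=0$.
\item[(c)] If $d\ge1$, there are a field $u\in L^2_tL^4_x$ with
$|u|^2+|\Div u|\in L^{1+d/2}_{t,x}$ and a datum $\rho_0\in L^2$ for which no
weak $L^2$ solution exists.
\end{enumerate}
\end{proposition}

We leave two questions open. We do not know whether finite energy alone implies
uniqueness for signed solutions. We also do not determine the best spatial
exponent for $d\le3$, where \eqref{eq:LPS} includes some values $p<4$.

Let us describe the uniqueness proof. Zvonkin's method removes the drift by the
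map $x\mapsto x+U$, where $U$ solves a resolvent equation with parameter
$\lambda$, and it leaves the new drift $\lambda U$. For supercritical $u$, no
choice of $\lambda$ need make this map bi-Lipschitz. We therefore split $u$ into
pieces $u_j$ of amplitude about $2^j$, $j\le J$, and give each piece its own
parameter $\lambda_j\approx4^jJ^2$. The corrector $U_j$ then has Lipschitz
constant $O(1/J)$, so the sum of the correctors is still a bi-Lipschitz change of
variables. The gradient of $\lambda_jU_j$ is, on average, of size
$\sqrt{\lambda_j}\,|u_j|\approx J|u_j|^2$. Since the large values of $u$ carry
little energy, the new drift has Sobolev norm $o(J)$. The part of $u$ above
$2^J$ is $O(2^{-J})$ in $L^1$. This suffices for a logarithmic estimate at the
length scale $2^{-J}$.

The logarithmic estimate is in the spirit of Crippa and De Lellis \cite{CDL}.
For signed solutions we use the Kantorovich--Rubinstein distance with
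logarithmic cost, following Seis \cite{Seis}; see \cite{LiLuo} for
Fokker--Planck equations. Existence is obtained by duality and weak compactness,
as in \cite{GK}, with Moser iteration in place of the $W^{2,p}$ estimates used
there.

\section{Background material}

\subsection{Geometric framework}

By \eqref{eq:span}, the formula $g^{-1}=\frac12\sum_ia_i\otimes a_i$ defines a
Riemannian metric $g$. If $\Delta$ is its Laplace--Beltrami operator, then
$\frac12\sum_ia_ia_i=\Delta+b$ for a smooth vector field $b$. We put
$$
v:=u+b,
$$
so that the generator of \eqref{eq:SDE} is $\Delta+v$. Equation \eqref{eq:weak}
does not involve the metric, and the integrability hypotheses of the uniqueness
statements are unaffected when $(h,u)$ is replaced by $(g,v)$. Except in
Sections \ref{sec:L2} and \ref{sec:main}, all norms, densities and derivatives
refer to $g$. We write $\dd$ for the distance and $P_s=e^{s\Delta}$, and we omit
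the volume element from integrals. We fix a smooth embedding
$\iota:M\to\R^n$, so that $|\iota(x)-\iota(y)|$ is comparable to $\dd(x,y)$.

There is $c\ge1$ such that, for $0<s\le T+1$,
\begin{equation}\label{eq:heat}
|P_sf(x)-P_sf(y)|\le\frac{C\,\dd(x,y)}{\sqrt s}
\bigl(P_{cs}|f|(x)+P_{cs}|f|(y)\bigr).
\end{equation}
If $\nu$ is a probability measure, $m(t)=1+P_t\nu$, and $J\ge1$, then
\begin{equation}\label{eq:weight}
|\nabla\log m|^2+|\partial_t\log m|\le C_1J/t
\qquad\text{for }4^{-J}\le t\le cT .
\end{equation}
Both facts are derived in Section \ref{sec:app}.

Let $\HL_R$ be the centered Hardy--Littlewood operator over balls of radius at
most $R$, and let $\HL=\HL_\infty$. These operators preserve continuity and are
bounded on $L^p(M)$ for $p>1$. For $f\in C^1(M)$ and $R\ge C\dd(x,y)$ one has
\cite{HK}
\begin{equation}\label{eq:Haj}
|f(x)-f(y)|\le C\,\dd(x,y)\bigl(\HL_R|\nabla f|(x)+\HL_R|\nabla f|(y)\bigr).
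\end{equation}
For $f=f(t,x)$, extended by zero in time, let $\mathcal Mf$ be the
Hardy--Littlewood maximal function in $t$ of
$\sup_{s\le c(T+1)}P_s|f(t)|\le C\HL f(t)$. By the Fefferman--Stein inequality
\cite{FS}, $\mathcal M$ is bounded on $L^q_tL^p_x$ for $1<p,q<\infty$. If
$k\ge0$ is nondecreasing on $(0,s)$ and $0\le\sigma(t)\le c(T+1)$, then
\begin{equation}\label{eq:mono}
\int_0^sk(t)P_{\sigma(t)}|f(t)|\,dt\le C\norm{k}_{L^1(0,s)}\mathcal Mf(s).
\end{equation}
Finally, we use maximal regularity \cite{HP}: if $1<p<\infty$ and $U$ vanishes
at the final time of a bounded interval, then
\begin{equation}\label{eq:maxreg}
\norm{\nabla^2U}_{L^2_tL^p_x}\le C\norm{(\partial_t+\Delta)U}_{L^2_tL^p_x}.
\end{equation}

\subsection{Stochastic framework}

Given a smooth time-dependent vector field $w$, let $\Psi_{s,t}$ be the flow of
\eqref{eq:SDE} with $u$ replaced by $w-b$. Its generator is $\Delta+w$. By
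\cite{Kun}, $\Psi_{s,t}$ is a smooth random diffeomorphism independent of
$\F_s$, and $\EE\norm{D\Psi_{s,t}}_\infty\le2$ if $t-s$ is small enough,
depending on $w$.

For a weak solution $\rho$, the right-hand side of \eqref{eq:weak} defines a
continuous semimartingale in $H^{-k}(M)$, $k>2+d/2$. We call $t$ \emph{regular}
if this semimartingale equals $\rho(t)$ a.s. Almost every time is regular, and
we count the initial time as regular.

\begin{lemma}[Duhamel formula]\label{lem:Duhamel}
If $s<t$ are regular, then a.s., for all $\psi\in C^\infty(M)$,
$$
\act{\rho(t)-(\Psi_{s,t})_\#\rho(s)}{\psi}
=\int_s^t\act{\rho(\sigma)}{(v-w)(\psi\circ\Psi_{\sigma,t})}\,d\sigma .
$$
\end{lemma}

\begin{proof}
For smooth $f$, the adapted field $\eta_\sigma=f\circ\Psi_{s,\sigma}^{-1}$ is a
smooth semimartingale with \cite{Kun}
$$
d\eta=\Bigl(\frac12\sum_ia_ia_i\eta-(w-b)\eta\Bigr)d\sigma-\sum_ia_i\eta\,dW^i .
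$$
Apply It\^o's product rule in $H^{-k}\times H^k$. The martingale terms cancel,
and the cross variation cancels the second order terms. Hence
$d\act{\rho}{\eta}=\act{\rho}{(v-w)\eta}\,d\sigma$. By density, the integrated
identity holds a.s.\ for all $f$ at once, and we may take
$f=\psi\circ\Psi_{s,t}$.
\end{proof}

\section{A multiscale change of variables}\label{sec:change}

This section is deterministic. Let $J$ be a large integer. We consider a time
interval $I=[t_0,t_1]$, a vector field $v$ and a weight $m\ge0$ in one of two
situations:
\begin{enumerate}
\item[(A)] $I=[1,1+T]$, $v\in L^2(I;L^{2r'}(M))$ and
$m\in L^\infty(I;L^r(M))$, where $1<r\le\infty$;
\item[(B)] $I=[4^{-J},T]$, $m(t)=1+P_t\nu$ for a probability measure $\nu$, and
$\int_0^T\!\int_M|v|^2m<\infty$.
\end{enumerate}
Case (A) will serve for Theorem \ref{thm:unique} and case (B) for Theorem
\ref{thm:energy}. Constants may depend on $v$ and $m$, but not on $J$. We write
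$\iint$ for the integral over $I\times M$.

\begin{proposition}[change of variables]\label{prop:change}
In both cases there exist a smooth vector field $w$, a smooth map
$\Phi:I\times M\to\R^n$, and a continuous function $\Theta\ge0$ with the
following properties. Put $\beta=(\partial_t+\Delta+w)\Phi$. At each time
$t\in I$, and for all $x\ne y$,
\begin{gather}
C^{-1}\dd(x,y)\le|\Phi(x)-\Phi(y)|\le C\,\dd(x,y),\label{eq:bilip}\\
\frac{|\beta(x)-\beta(y)|}{\dd(x,y)}
+\sum_i\frac{|a_i\Phi(x)-a_i\Phi(y)|^2}{\dd(x,y)^2}
\le\Theta(x)+\Theta(y).\label{eq:Theta}
\end{gather}
Moreover,
\begin{equation}\label{eq:cost}
\iint\bigl(\Theta+2^J|v-w|\bigr)m=o(J)\qquad\text{as }J\to\infty .
\end{equation}
\end{proposition}

For a small $\eps>0$, to be fixed independently of $J$, define
$$
\eps_0=\eps,\quad\kappa_0=\frac J{\eps^2},\qquad
\eps_j=\frac\eps J,\quad\kappa_j=\frac{4^jJ^3}{\eps^2}\quad(1\le j\le J),
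\qquad\lambda_j(t)=\frac{\kappa_j}t .
$$
For $0<t<s$ put
$$
q_j(t,s)=\sqrt{\frac{\kappa_j}{s(s-t)}}\Bigl(\frac ts\Bigr)^{\kappa_j-1},
\qquad m_j(s)=\int_{t_0}^sq_j(t,s)P_{c(s-t)}m(t)\,dt .
$$
The kernel $q_j$ is increasing in $t$. The beta function satisfies
$\sqrt\kappa\,B(\kappa,\frac12)\le2$ for $\kappa\ge1$, and therefore
\begin{equation}\label{eq:mass}
\int_0^sq_j(t,s)\,dt\le2,\qquad\int_t^\infty q_j(t,s)\,ds\le3 .
\end{equation}

We shall need to control $\max_jm_j$. In case (A) with $r<\infty$ this function
need not be bounded in $L^\infty_tL^r_x$ uniformly in $J$. The next lemma
supplies correction factors that repair this.

\begin{lemma}[correction factors]\label{lem:omega}
If $\eps$ is small, there are continuous functions
$\omega_0\ge\omega_1\ge\dots\ge\omega_J\ge1$ on $I$ such that
\begin{equation}\label{eq:omega}
\int_t^{t_1}q_j(t,s)\,\omega_j(s)\,ds\le C,
\end{equation}
and such that $\bar m:=\max_j(m_j/\omega_j)$ satisfies
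$\norm{\bar m}_{L^\infty_tL^r_x}\le C$ in case {\rm(A)} and $\bar m\le Cm$ in
case {\rm(B)}. The constant $C$ does not depend on $\eps$.
\end{lemma}

\begin{proof}
In case (B) take $\omega_j=1$. Bernoulli's inequality gives
$s\le t+c(s-t)\le s(s/t)^c$. Thus, by \eqref{eq:weight}, if $\eps^{-2}\ge2cC_1$,
$$
P_{c(s-t)}m(t)=m\bigl(t+c(s-t)\bigr)\le(s/t)^{\kappa_j/2}m(s).
$$
Hence $m_j\le\sqrt{\kappa_j}\,B(\kappa_j/2,\frac12)\,m\le3m$. In case (A) with
$r=\infty$, we again take $\omega_j=1$ and use \eqref{eq:mass}.

Consider case (A) with $r<\infty$. Each $m_j$ is continuous from $I$ to
$L^r(M)$. Put
$$
S_j=\max_{j\le l\le J}m_l,\quad S_{J+1}=0,\qquad
N_j(s)=1+\int_MS_j(s)^r,\qquad\omega_j=N_j^{2/r}.
$$
Since $N_j$ is nonincreasing in $j$,
$$
\frac{m_j^r}{N_j^2}\le\sum_{l=j}^J\frac{S_l^r-S_{l+1}^r}{N_j^2}
\le\sum_{l=0}^J\frac{S_l^r-S_{l+1}^r}{N_l^2}.
$$
It follows that $\int_M\bar m^r\le\sum_l(N_l-N_{l+1})/N_l^2\le1$ at every time.

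To prove \eqref{eq:omega}, note that for $t<s$ in $[1,1+T]$,
\begin{equation}\label{eq:qexp}
q_j(t,s)\le\sqrt{\frac{\kappa_j}{s-t}}\;e^{-c_1\kappa_j(s-t)},
\qquad c_1=\frac1{2(1+T)} .
\end{equation}
Let $I'$ be an interval of length $1/\kappa_j$, and let $I''$ be $I'$ extended
to the left by $1/\kappa_j$. We split $m$ according to whether $t\in I''$. By
\eqref{eq:mono}, \eqref{eq:qexp} and Minkowski's inequality, for $s\in I'\cap I$,
$$
\norm{S_j(s)}_{L^r}\le C\norm{\mathcal M(m1_{I''})(s)}_{L^r}
+C\sum_{l\ge j}e^{-c_1\kappa_l/\kappa_j}.
$$
The sum is bounded because $\kappa_{l+1}\ge4\kappa_l$. Since $\mathcal M$ is
bounded on $L^6_tL^r_x$ and $\omega_j\le(1+\norm{S_j}_{L^r})^2$, we obtain
$\int_{I'\cap I}\omega_j^3\le C/\kappa_j$. Now cover $[t,t_1]$ by consecutive
intervals of length $1/\kappa_j$. By \eqref{eq:qexp}, the $L^{3/2}$ norm of
$q_j(t,\cdot)$ on the $k$th one is at most $C\kappa_j^{1/3}e^{-c_1k}$.
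H\"older's inequality gives \eqref{eq:omega}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:change}]
\texttt{Step 1:} Decomposition of $v$.

Define the thresholds
$$
\theta_j(t)=\eps_j\,\omega_j(t)\sqrt{\lambda_j(t)}=2^j\omega_j(t)\sqrt{J/t},
\qquad0\le j\le J .
$$
Let $v_j$ equal $v$ at the points where $j$ is the least index with
$|v|\le\theta_j$, and zero elsewhere. Let $v_\infty=v-\sum_jv_j$. If $j\ge1$ and
$v_j\ne0$, then $|v|>\theta_{j-1}\ge\theta_j/2$. If $v_\infty\ne0$, then
$|v|>\theta_J$. Consequently,
\begin{equation}\label{eq:levels}
\sqrt{\lambda_j}\,|v_j|\le\frac{2J}{\eps\,\omega_j}|v_j|^2\quad(j\ge1),
\qquad2^J|v_\infty|\le\sqrt{t/J}\,|v|^2 .
\end{equation}
The fields $v_1,\dots,v_J$ are carried by disjoint subsets of $\{t|v|^2>J\}$. By
Lemma \ref{lem:omega} and dominated convergence, together with H\"older's
inequality in case (A),
\begin{equation}\label{eq:tail}
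E_J:=\sum_{j=1}^J\iint|v_j|^2(m+\bar m)\to0\qquad\text{as }J\to\infty .
\end{equation}

Since $\theta_j$ is continuous, $v_j$ is an a.e.\ limit of smooth fields bounded
by $2\theta_j$. We can therefore choose smooth $w_j$ with $|w_j|\le2\theta_j$ and
\begin{equation}\label{eq:approx}
\sum_{j=0}^J\Bigl(\norm{w_j-v_j}_*
+\iint|w_j-v_j|\bigl(2^Jm+\sqrt{\lambda_j}\,m_j\bigr)\Bigr)\le1 .
\end{equation}
Here $\norm{\cdot}_*$ is the norm of $L^2(I;L^{2r'})$ in case (A), and that of
$L^2(I\times M,m)$ in case (B). Put $w=\sum_jw_j$. By \eqref{eq:levels},
$\iint2^J|v-w|m\le C$.

\medskip
\texttt{Step 2:} Construction of $\Phi$.

We look for $\Phi=\iota+U$, with $U=\sum_{j=0}^JU_j$ and
\begin{equation}\label{eq:Uj}
U_j(t)=\int_t^{t_1}\Bigl(\frac ts\Bigr)^{\kappa_j}P_{s-t}F_j(s)\,ds,
\qquad F_j=w_j\Phi .
\end{equation}
Equivalently, $(\partial_t+\Delta-\lambda_j)U_j=-F_j$ and $U_j(t_1)=0$. By
\eqref{eq:heat} and \eqref{eq:omega},
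$$
\norm{\nabla U_j}_\infty\le C\eps_j\norm{\nabla\Phi}_\infty
\sup_t\int_t^{t_1}q_j(t,s)\omega_j(s)\,ds\le C\eps_j\norm{\nabla\Phi}_\infty,
$$
with $C$ independent of $\eps$. Since $\sum_j\eps_j=2\eps$, for small $\eps$ the
map defined by \eqref{eq:Uj} is a contraction for the quantity
$\norm{\nabla U}_\infty$. Its fixed point satisfies
$\norm{\nabla U}_\infty\le C\eps$. We now fix $\eps$ so small that
\eqref{eq:bilip} holds. The $U_j$ solve a linear parabolic system with smooth
coefficients, so they are smooth. Furthermore,
$$
|F_j|\le C|w_j|,\qquad\beta=\Delta\iota+\sum_{j=0}^J\lambda_jU_j .
$$

\texttt{Step 3:} The drift.

We have $\lambda_j(t)(t/s)^{\kappa_j}(s-t)^{-1/2}=q_j(t,s)\sqrt{\lambda_j(s)}$.
Hence \eqref{eq:heat} gives
$$
|\beta(x)-\beta(y)|\le C\,\dd(x,y)\bigl(1+K(x)+K(y)\bigr),
$$
where $K$ is the continuous function
$$
K(t)=\sum_{j=0}^J\int_t^{t_1}q_j(t,s)P_{c(s-t)}
\Bigl(\sqrt{\lambda_j(s)}\,|w_j(s)|\Bigr)ds .
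$$
By the symmetry of the heat semigroup and
\eqref{eq:levels}--\eqref{eq:approx},
$$
\iint Km=\sum_{j=0}^J\iint\sqrt{\lambda_j}\,|w_j|\,m_j
\le1+C\sqrt J\iint\frac{|v|\,m_0}{\sqrt t}+CJE_J .
$$
In case (A) the last double integral is bounded, because $m_0$ is bounded in
$L^\infty_tL^r_x$ by \eqref{eq:mass}. In case (B), $m_0\le3m$ and the function
$e(t)=\int_M|v|^2m$ is integrable on $(0,T)$. For any fixed small $\sigma>0$, the
double integral is then at most
$$
C\int_{4^{-J}}^T\sqrt{\frac{e(t)}t}\,dt
\le C\sqrt J\Bigl(\int_0^\sigma e\Bigr)^{1/2}+C_\sigma ,
$$
so it is $o(\sqrt J)$. In both cases, $\iint Km=o(J)$.

\medskip
\texttt{Step 4:} The diffusion coefficients.

We shall find a continuous $G\ge0$ with $\iint G^2m=o(J)$ and
\begin{equation}\label{eq:G}
|a_i\Phi(x)-a_i\Phi(y)|\le C\,\dd(x,y)\bigl(1+G(x)+G(y)\bigr).
\end{equation}
Then $\Theta=C(1+K+G^2)$ has all the required properties. Note that
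$|\nabla(a_i\Phi)|\le C(1+|\nabla^2U|)$.

In case (A), take $G=\HL|\nabla^2U|$, so that \eqref{eq:G} follows from
\eqref{eq:Haj}. The kernel
$\lambda_j(t)(t/s)^{\kappa_j}=\kappa_js^{-1}(t/s)^{\kappa_j-1}$ is increasing in
$t$ and has integral $1$ over $(0,s)$. By \eqref{eq:mono}, for every $f\ge0$,
$$
\iint f\sum_j\lambda_j|U_j|\le C\iint\mathcal Mf\sum_j|w_j| .
$$
Duality yields
$\norm{\sum_j\lambda_jU_j}_*\le C\norm{\sum_j|w_j|}_*\le C(1+\norm{v}_*)$. Since
$(\partial_t+\Delta)U=\sum_j(\lambda_jU_j-F_j)$, estimate \eqref{eq:maxreg} gives
$\norm{G}_*\le C$. Thus $\iint G^2m\le C$.

In case (B), put $R=\sqrt{t/J}$ and
$$
G=\HL_{CR}|\nabla^2U|+R^{-1}|\nabla U| .
$$
Inequality \eqref{eq:G} follows from \eqref{eq:Haj} if $\dd(x,y)\le R$, and from
the triangle inequality otherwise. By \eqref{eq:weight}, $m(t)$ varies by a
bounded factor on balls of radius $CR$. Hence
$\HL_{CR}f\le Cm^{-1/2}\HL(m^{1/2}f)$. As $R^{-2}\le\lambda_j$, we obtain
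\begin{equation}\label{eq:GB}
\norm{G}_*\le C\sum_{j=0}^J
\Bigl(\norm{\nabla^2U_j}_*+\bigl\|\sqrt{\lambda_j}\,\nabla U_j\bigr\|_*\Bigr).
\end{equation}
Bochner's formula, applied to each component of $U_j$, reads
$$
\tfrac12(\partial_t+\Delta)|\nabla U_j|^2
=|\nabla^2U_j|^2+\lambda_j|\nabla U_j|^2
+\operatorname{Ric}(\nabla U_j,\nabla U_j)-\nabla U_j\cdot\nabla F_j .
$$
We integrate against $m$, using $\partial_tm=\Delta m$ and $U_j(t_1)=0$. For
large $J$ the Ricci term is absorbed by $\lambda_j\ge J/T$, and we find
$$
\iint\Bigl(|\nabla^2U_j|^2+\frac{\lambda_j}2|\nabla U_j|^2\Bigr)m
\le-\iint F_j\cdot\bigl(\Delta U_j+\nabla\log m\cdot\nabla U_j\bigr)m .
$$
Since $|\nabla\log m|^2\le C_1\lambda_j$, the $j$th term in \eqref{eq:GB} is at
most $C\norm{F_j}_*\le C\norm{w_j}_*$. By the Cauchy--Schwarz inequality and
\eqref{eq:tail},
$$
\norm{G}_*\le C+C\sum_{j=1}^J\norm{v_j}_*\le C+C\sqrt{JE_J}=o(\sqrt J).
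\qedhere
$$
\end{proof}

\section{Uniqueness for weak solutions, proof of Theorem \ref{thm:unique}}

Let $\rho$ be the difference of two solutions. It is a weak solution with zero
datum, and $\psi=1$ in \eqref{eq:weak} shows that its total mass is zero. After
a translation of time we are in case (A), with $m=\EE|\rho|$. Let
$w,\Phi,\Theta$ be given by Proposition \ref{prop:change}, and put
$\delta=2^{-J}$. The function
$$
D_t(x,y)=\log\bigl(1+\delta^{-1}|\Phi(t,x)-\Phi(t,y)|\bigr)
$$
is a metric on $M$. For a signed measure $\mu$ of total mass zero, define
$$
\norm{\mu}_t=\sup\bigl\{\act{\mu}{\psi}:\ |\psi(x)-\psi(y)|\le D_t(x,y)\bigr\}
=\min_\pi\int D_t\,d\pi .
$$
The minimum is over the couplings $\pi$ of $\mu^+$ and $\mu^-$, and the equality
is the Kantorovich--Rubinstein theorem.

\begin{lemma}[logarithmic estimate]\label{lem:log}
For every regular time $t$,
$$
\EE\norm{\rho(t)}_t\le C\iint\bigl(\Theta+\delta^{-1}|v-w|\bigr)m ,
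$$
with $C$ independent of $J$.
\end{lemma}

\begin{proof}
Fix $J$ and consider times $s<s'\le s+\tau$, where $\tau$ is small. For $x\ne y$
the process
$\zeta_\sigma=\Phi(\sigma,\Psi_{s,\sigma}x)-\Phi(\sigma,\Psi_{s,\sigma}y)$ never
vanishes. Its drift and diffusion coefficients are the differences of $\beta$
and of $a_i\Phi$ at the two points. The function $\log(1+|\zeta|/\delta)$ has
gradient bounded by $|\zeta|^{-1}$ and Hessian bounded by $C|\zeta|^{-2}$. By
It\^o's formula, \eqref{eq:bilip} and \eqref{eq:Theta},
$$
\EE D_{s'}(\Psi_{s,s'}x,\Psi_{s,s'}y)
\le D_s(x,y)+C\tau\bigl(\Theta(s,x)+\Theta(s,y)+\gamma_\tau\bigr).
$$
Here $\gamma_\tau\to0$ as $\tau\to0$, uniformly in $s,x,y$, because $\Theta$ is
continuous. Integrating against an optimal coupling, we find, for every
deterministic $\mu$ of total mass zero,
\begin{equation}\label{eq:step}
\EE\norm{(\Psi_{s,s'})_\#\mu}_{s'}
\le\norm{\mu}_s+C\tau\int_M\bigl(\Theta(s)+\gamma_\tau\bigr)\,d|\mu| .
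\end{equation}

Now let $s$ and $s'$ be regular. The functions $\psi$ admissible for
$\norm{\cdot}_{s'}$ have Lipschitz constant at most $C/\delta$. They are
therefore uniform limits of smooth functions with gradient at most $C/\delta$,
and Lemma \ref{lem:Duhamel} gives
$$
\norm{\rho(s')-(\Psi_{s,s'})_\#\rho(s)}_{s'}
\le\frac C\delta\int_s^{s'}\norm{D\Psi_{\sigma,s'}}_\infty
\int_M|v-w|\,|\rho(\sigma)|\,d\sigma .
$$
The map $\Psi_{\sigma,s'}$ is independent of $\rho(\sigma)$, and
$\EE\norm{D\Psi_{\sigma,s'}}_\infty\le2$. Applying \eqref{eq:step} conditionally
on $\F_s$, we arrive at
$$
\EE\norm{\rho(s')}_{s'}\le\EE\norm{\rho(s)}_s
+C\tau\int_M\bigl(\Theta(s)+\gamma_\tau\bigr)m(s)
+\frac C\delta\int_s^{s'}\!\!\int_M|v-w|\,m .
$$
We sum this inequality over the partition of $[t_0,t]$ by the points
$t_0+\sigma+k\tau$, $k\ge0$. These points are all regular for a.e.\
$\sigma\in(0,\tau)$, and the first two terms on the right vanish when $s=t_0$.
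It remains to average over $\sigma$ and let $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
By \eqref{eq:bilip} and the concavity of the logarithm,
$D_t(x,y)\ge C^{-1}J\,\dd(x,y)$ for large $J$. Lemma \ref{lem:log} and
\eqref{eq:cost} thus give, for every regular $t$ and $\psi\in C^\infty(M)$,
$$
\EE|\act{\rho(t)}{\psi}|\le\frac CJ\norm{\nabla\psi}_\infty\EE\norm{\rho(t)}_t
\to0\qquad\text{as }J\to\infty .
$$
Hence $\rho=0$.
\end{proof}

\section{$L^2$ estimate for smooth velocity fields}\label{sec:L2}

In this section and the next we return to the metric $h$.

\begin{lemma}[$L^2$ estimate]\label{lem:L2}
Let $u_1,u_2,\Gamma$ be smooth and satisfy \eqref{eq:div}, and let $\Psi$ be the
flow of \eqref{eq:SDE} with $u=u_1+u_2$. For $\rho_0\in L^2(M)$, the process
$\rho(t)=(\Psi_{0,t})_\#\rho_0$ is a weak $L^2$ solution satisfying
\eqref{eq:L2}. The constant depends on $u$ only through an upper bound for the
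$L^p$ norm of $\Lambda=1+|u_1|^2+\Gamma$.
\end{lemma}

\begin{proof}
Equation \eqref{eq:weak} follows from It\^o's formula and the stochastic Fubini
theorem. Fix $t_1\le T$, and let $\phi(t,x)>0$ be the expectation of the
reciprocal of the Jacobian of $\Psi_{t,t_1}$ at $x$. A change of variables gives
\begin{equation}\label{eq:dual}
\EE\int_M\rho(t_1)^2=\int_M\rho_0^2\,\phi(0).
\end{equation}
By the Liouville and Feynman--Kac formulas, $\phi$ is the smooth solution of
$$
\partial_t\phi+\frac12\sum_i(a_i-\Div_ha_i)^2\phi+u\phi-(\Div_hu)\phi=0,
\qquad\phi(t_1)=1 ,
$$
where $a_i$ and $u$ act as derivations. We must bound $\phi$.

Let $k\ge2$ and $f=\phi^{k/2}$. Multiply the equation by $k\phi^{k-1}$ and
integrate over $M$. The terms containing $u$ contribute
$$
-(k+1)\int_Mf^2\Div_hu\le(k+1)\int_M\bigl(\Gamma f^2+2|u_1|\,f\,|\nabla f|\bigr).
$$
Using \eqref{eq:span} and Young's inequality, we obtain, with $c_0>0$ and $C$
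independent of $k$,
$$
-\frac d{dt}\int_Mf^2+c_0\int_M|\nabla f|^2\le Ck^2\int_M\Lambda f^2 .
$$
The space $L^\infty_tL^2_x\cap L^2_tH^1_x$ embeds into $L^{2\chi}_{t,x}$, where
$\chi=1+2/d$. Hence, with all norms taken over $[s,t_1]\times M$,
$$
\norm{\phi}_{L^{k\chi}}^k\le C+Ck^2\norm{\Lambda}_{L^p}\norm{\phi}_{L^{kp'}}^k .
$$
The condition $p>1+d/2$ means that $\chi>p'$. Iterating along
$k=2(\chi/p')^l$, $l\ge0$, gives
$\norm{\phi}_{L^\infty}\le C(1+\norm{\phi}_{L^{2p'}})$, uniformly in $s$. Thus
$$
\norm{\phi(s)}_\infty^{2p'}\le C+C\int_s^{t_1}\norm{\phi(t)}_\infty^{2p'}dt ,
$$
and Gr\"onwall's inequality completes the proof.
\end{proof}

\section{Proof of main result, Theorem \ref{thm:main}}\label{sec:main}

Since $\norm{\EE|\rho(t)|}_{L^2(M)}\le\norm{\rho(t)}_{L^2(\Omega\times M)}$,
uniqueness is the case $r=2$ of Theorem \ref{thm:unique}.

For existence we regularize as in \cite{GK}. Let $\mathcal E_\tau$ be the
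de Rham--Hodge semigroup on vector fields. For $1<q<\infty$ it is strongly
continuous on $L^q$, and $\Div_h\mathcal E_\tau=e^{\tau\Delta_h}\Div_h$. Extend
the data by zero in time. Apply $\mathcal E_\tau$ to $u_1$ and $u_2$, apply
$e^{\tau\Delta_h}$ to $\Gamma$, and mollify all three in time. The resulting
smooth data satisfy \eqref{eq:div} uniformly in $\tau\le1$, and
$u^\tau=u_1^\tau+u_2^\tau$ converges to $u$ in $L^2_{t,x}$.

By Lemma \ref{lem:L2}, the corresponding solutions $\rho^\tau$ satisfy
\eqref{eq:L2} uniformly. Along a subsequence they converge weakly-$*$ in
$L^\infty_tL^2_{\omega,x}$ to a limit $\rho$ satisfying \eqref{eq:L2}. The
processes that are progressively measurable for the filtration of $W$ form a
closed subspace of $L^2_{t,\omega,x}$, so $\rho$ is one of them. The It\^o
integral is a bounded linear operator and hence weakly continuous. Moreover,
$u^\tau\psi\to u\psi$ strongly in $L^2_{t,x}$. We can therefore pass to the limit
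in each term of \eqref{eq:weak}. \qed

\section{Solutions of finite energy, proof of Theorem \ref{thm:energy}}

\subsection{Reduction to a weighted bound}

It is enough to prove that $X_T=Y_T$ a.s.\ on $\{\tau=T\}$, because the same
argument applies with $T$ replaced by any smaller rational time. After $\tau$ we
continue $X$ and $Y$ by the equation with $u=-b$. Both processes then have
generator $\Delta+1_{\{t\le\tau\}}v$.

Let $\nu$ be the law of $X_0$. Let $\mathbf P_\nu$ be the law of the diffusion
$B$ with generator $\Delta$ and initial law $\nu$. We claim that the laws of $X$
and $Y$ are absolutely continuous with respect to $\mathbf P_\nu$. Indeed,
$v=\frac12\sum_ig(v,a_i)a_i$. By Girsanov's theorem we can remove this drift up
to the time at which $\int_0^{t\wedge\tau}|v(s,X_s)|^2ds$ reaches $k$. The new
probability is equivalent to the old one and agrees with it on $\F_0$. On the
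event that the level $k$ is not reached, $X$ coincides with a process whose law
under the new probability is $\mathbf P_\nu$. These events exhaust $\Omega$,
which proves the claim.

We now localize $v$ by a classical device for additive functionals. Put
$$
A_t=\int_t^T|v(s,B_s)|^2ds,\qquad\varphi(t,x)=\mathbf E_{t,x}\,e^{-A_t},
\qquad v^{(\ell)}=v\,1_{\{\varphi>1/\ell\}} .
$$
On every path, $\int_0^T|v(t,B_t)|^2e^{-A_t}dt\le1$. If $B$ is started from the
measure $\nu+V_g$, its density at time $t$ is $m(t)=1+P_t\nu$. The Markov
property gives $\int_0^T\!\int_M|v|^2\varphi\,m\le1+V_g(M)$. Thus each
$v^{(\ell)}$ falls under case (B).

Under $\mathbf P_\nu$, the martingale
$N_t=\mathbf E_\nu[e^{-A_0}\mid B_s,\,s\le t]$ satisfies $N_t\le\varphi(t,B_t)$
for a.e.\ $t$, almost surely. A nonnegative martingale that reaches zero stays
there, so $\inf_tN_t>0$ a.s.\ on $\{N_T>0\}=\{A_0<\infty\}$. By absolute
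continuity, the events
$$
\Omega_\ell=\bigl\{\tau=T,\ \text{and }v=v^{(\ell)}\text{ at }(t,X_t)
\text{ and }(t,Y_t)\text{ for a.e.\ }t\bigr\}
$$
increase to $\{\tau=T\}$, up to a null set.

\subsection{Pathwise uniqueness}

Fix $\ell$ and apply Proposition \ref{prop:change} to $v^{(\ell)}$. Put
$\delta=2^{-J}$ and $\Xi=\Theta+\delta^{-1}|v^{(\ell)}-w|$. By \eqref{eq:cost},
$\mathbf E_\nu\int_I\Xi(t,B_t)\,dt=o(J)$. Convergence in probability is inherited
by absolutely continuous measures. Hence
$$
H_J:=\int_{\delta^2}^T\bigl(\Xi(t,X_t)+\Xi(t,Y_t)\bigr)dt
\quad\text{satisfies}\quad H_J/J\to0\ \text{in probability}.
$$
Let $\zeta_t=\Phi(t,X_t)-\Phi(t,Y_t)$ and
$f(\zeta)=\frac12\log(1+|\zeta|^2/\delta^2)$. We have
$|\nabla f|\le\min\{|\zeta|^{-1},\delta^{-1}\}$ and
$|\nabla^2f|\le C|\zeta|^{-2}$. It\^o's formula, \eqref{eq:bilip} and
\eqref{eq:Theta} give
$$
f(\zeta_T)\le f(\zeta_{\delta^2})+CH_J+L_J\qquad\text{on }\Omega_\ell ,
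$$
where $L_J$ is a stochastic integral with quadratic variation at most $CH_J$. In
particular $L_J/J\to0$ in probability.

Next, $\int_0^{\delta^2\wedge\tau}|v(t,X_t)|\,dt\le
\delta(\int_0^\tau|v(t,X_t)|^2dt)^{1/2}$. So $\dd(X_{\delta^2},X_0)/\delta$ is
bounded in probability, and the same holds for $Y$. Thus $f(\zeta_{\delta^2})$ is
bounded in probability. We conclude that $f(\zeta_T)/J\to0$ in probability on
$\Omega_\ell$. But $\zeta_T=\iota(X_T)-\iota(Y_T)$, so $f(\zeta_T)/J\to\log2$
wherever $X_T\ne Y_T$. Therefore $X_T=Y_T$ a.s.\ on $\Omega_\ell$, and we let
$\ell\to\infty$.

For the equation in $\R^d$, stop both solutions when one of them leaves a large
ball, and regard this ball as a subset of a larger flat torus.

The Yamada--Watanabe argument (see \cite{Kur}) applies within the class of
solutions of finite energy, because this class is defined by the law of $X$. Two
such weak solutions with the same initial law, coupled to be conditionally
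independent given $(X_0,W)$, must coincide. Hence
\begin{equation}\label{eq:S}
X=S(X_0,W)
\end{equation}
for a non-anticipating map $S$ that depends only on the coefficients and on the
law of $X_0$. This proves (i).

\subsection{Nonnegative solutions}

We use the superposition principle of Lacker, Shkolnikov, and Zhang
\cite[Theorem 1.3]{LSZ}, in the following form. Let $\rho$ be a continuous,
probability-valued solution of the It\^o form of a stochastic continuity
equation in $\R^n$, adapted to a filtration $\{\mathcal G_t\}$ with
$\mathcal G_T$ countably generated. Suppose that the drift and the diffusion
matrix are in $L^p(d\rho(t)\,dt\,d\mathbb P)$ for some $p>1$. Then, on an
extension of the probability space, there is a solution $X$ of the corresponding
SDE, driven by the same Brownian motion, such that $\rho(t)$ is the conditional
law of $X_t$ given $\mathcal G_T$.

We apply this with $p=2$ to $\iota_\#\rho$, using the filtration generated by
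$\rho$ and $W$. The process $X$ stays on $\iota(M)$, solves \eqref{eq:SDE}, and
has finite energy. Since $\rho_0$ is deterministic, $X_0$ is independent of
$\mathcal G_T$. By \eqref{eq:S},
$\rho(t)=\int_M\delta_{S_t(x,W)}\,d\rho_0(x)$. This proves (ii). \qed

\section{On the sharpness of the exponents, proof of Proposition
\ref{prop:sharp}}

Here $\T^d=\R^d/2\pi\mathbb Z^d$ and $v=u$. We fix a smooth radial cutoff
$0\le\chi\le1$, supported in $\{|x|<1\}$ and equal to $1$ on $\{|x|\le1/2\}$. In
(a) and (b) it suffices to treat the lowest dimension, since one can add
variables on which nothing depends.

\subsection{The time exponent}

We use an unmixing mechanism of the type introduced by Depauw \cite{Dep}. For
the advection-diffusion equation, non-uniqueness in this range is due to
Moerschell and Sorella \cite{MS}.

Let $n_{2l}=(2^l,2^l)$, $n_{2l+1}=(2^{l+1},2^l)$, and $e_k(x)=e^{in_k\cdot x}$.
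Put $\tau_k=2^{-k}k^{-8}$, $t_k=\sum_{j\ge k}\tau_j$, and $T=t_1$. The vectors
$n_{k+1}$ and $n_k$ differ in one coordinate. Suppose that
$n_{k+1}=(\alpha',\gamma)$ and $n_k=(\alpha,\gamma)$; the other case is
symmetric. Let $f_k(x_1)\in[0,2\pi)$ be $(\alpha'-\alpha)x_1$ modulo $2\pi$, and
set
$$
u=\frac{f_k(x_1)}{\gamma\tau_k}\,\partial_2\qquad\text{for }t_{k+1}<t\le t_k .
$$
This field is divergence-free. It belongs to $L^q_tL^\infty_x$ for all $q<2$,
since $\sum_k2^{-kq/2}\tau_k^{1-q}<\infty$.

On each of these intervals \eqref{eq:SDE} is solved explicitly, and its flow
preserves volume. Let $\Psi_k$ be the flow from $t_{k+1}$ to $t_k$, and let
$Z_s=\sqrt2(W_{t_{k+1}+s}-W_{t_{k+1}})$. Then
$$
\frac{e_k\circ\Psi_k}{e_{k+1}}=\exp i\Bigl(n_k\cdot Z_{\tau_k}
+\frac1{\tau_k}\int_0^{\tau_k}\bigl(f_k(x_1+Z^1_s)-f_k(x_1)\bigr)ds\Bigr).
$$
Since $\norm{f_k(\cdot+y)-f_k}_{L^2}^2\le C2^{k/2}|y|$, it follows that
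$$
\norm{(\Psi_k)_\#e_{k+1}-e_k}_{L^2(\Omega\times\T^2)}
\le C(2^k\tau_k)^{1/4}=Ck^{-2}.
$$
The flow acts isometrically on $L^2$. Hence the solutions started from $e_k$ at
time $t_k$ form a Cauchy sequence in $L^\infty_tL^2_{\omega,x}$, away from $t=0$.
Their limit $\rho$ solves the equation on $(0,T]$, has modulus $1$, and satisfies
$\norm{\rho(t_k)-e_k}_{L^2}\to0$. Since $e_k\rightharpoonup0$ and
$u\in L^1_tL^\infty_x$, it is a weak solution with zero datum. Its real or
imaginary part proves (a).

\subsection{The space exponent}

Let $d=4$, $0<\eta<1$, $\gamma=2-\eta$, and $u=\chi\,x|x|^{-2-\eta}$. Then
$u\in L^p$ for $p<4/(1+\eta)$, and $\Div u$ is bounded from below. We shall let
the origin emit mass of both signs. For small $\eps>0$, put
$R=(|x|^2+\eps^2)^{1/2}$ and
$$
u_\eps=\chi\,xR^{-2-\eta},\qquad f_\eps=\chi\,\eps^2x_1R^{-7},\qquad
\sigma=\chi\,\eps^2R^{-4-\eta}.
$$
Let $\rho_\eps$ be the smooth solution of \eqref{eq:target} with velocity
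$u_\eps$, source term $f_\eps\,dt$, and zero datum. Since
$|f_\eps|\le\sigma R^{-\gamma}$, the function $Z=\EE\rho_\eps^2$ satisfies
$$
\mathcal AZ:=\partial_tZ-\Delta Z+u_\eps\cdot\nabla Z+(2\Div u_\eps-\sigma)Z
=2f_\eps\EE\rho_\eps-\sigma Z\le\sigma R^{-2\gamma}.
$$

Consider $\bar Z=\chi R^{-2\gamma}e^{AR^\eta}+1-\chi$. On $\{|x|\le1/2\}$,
\begin{align*}
\Div u_\eps&=\gamma R^{-2-\eta}+(2+\eta)\sigma,\\
u_\eps\cdot\nabla\log\bar Z&=-2\gamma R^{-2-\eta}+2\gamma\sigma
+A\eta\,(R^{-2}-R^\eta\sigma).
\end{align*}
Where also $AR^\eta\le1$, we have $|\Delta\bar Z|\le C_0R^{-2}\bar Z$ with an
absolute constant $C_0$. Choose $A=C_0/\eta$. Then
$\mathcal A\bar Z\ge6\sigma\bar Z\ge\sigma R^{-2\gamma}$ on a ball around the
origin that does not depend on $\eps$. Outside this ball all terms are bounded
uniformly in $\eps$, and $\bar Z$ is bounded from below. Hence $e^{Kt}\bar Z$ is
a supersolution for some $K$ independent of $\eps$, and the comparison principle
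gives
$$
\EE\rho_\eps^2\le C|x|^{-2\gamma}\in L^1(\T^4).
$$
We have $u_\eps\to u$ in $L^2$. Also $f_\eps\to0$ in distributions, because
$f_\eps$ is odd and $\int|x||f_\eps|\le C\eps$. As in Section \ref{sec:main}, a
subsequence of $\rho_\eps$ converges weakly-$*$ to a weak $L^2$ solution $\rho$
with zero datum.

To see that $\rho\ne0$, let $\psi=\chi\,x_1/|x|\in W^{2,1}(\T^4)$ and
$H_\eps=\Delta\psi+u_\eps\cdot\nabla\psi$. Then
$$
\int_0^T\!\!\int\psi\,\EE\rho_\eps\,dt
=\int_0^T(T-t)\int H_\eps\,\EE\rho_\eps\,dt+\frac{T^2}2\int f_\eps\psi .
$$
On $\{|x|\le1/2\}$ we have $H_\eps=\Delta\psi=O(|x|^{-2})$, and elsewhere
$H_\eps$ converges uniformly. Moreover $|\EE\rho_\eps|\le C|x|^{-\gamma}$, and
$|x|^{-2-\gamma}$ is integrable. If $\rho$ were zero, the first two integrals
would therefore tend to zero. This is impossible, since
$$
\int f_\eps\psi\to\int_{\R^4}\frac{y_1^2\,dy}{|y|\,(1+|y|^2)^{7/2}}>0 .
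$$
Taking $\eta$ small proves (b).

\subsection{The exponent of the divergence}

Let $T=1/2$, $\alpha(t)=1/\log(1/t)$, $\xi(y)=\chi(y)y$, and
$$
u(t,x)=-\alpha(t)\,t^{-1/2}\,\xi(x/\sqrt t).
$$
Since $\int_0^T\alpha^q\,dt/t<\infty$ for $q>1$, this field has the integrability
stated in (c). It is smooth for $t>0$. Let $\Psi$ be its flow, and suppose that
$\rho$ is a weak $L^2$ solution. Fix a regular time $t_1>T/2$ with
$\EE\norm{\rho(t_1)}_{L^2}^2<\infty$. By Lemma \ref{lem:Duhamel} with $w=u$, and
as in \eqref{eq:dual}, we have for regular $\tau\in(0,t_1)$
\begin{equation}\label{eq:lower}
\EE\int\rho(t_1)^2\ge\int(\EE\rho(\tau))^2\phi(\tau),\qquad
\phi(\tau,x)=\EE\,e^{-\int_\tau^{t_1}\Div u(t,\Psi_{\tau,t}x)\,dt}.
\end{equation}

By Duhamel's formula for the Fokker--Planck equation, the law of
$\Psi_{\tau,t}x$ differs in total variation from that of $x+\sqrt2W_{t-\tau}$ by
at most $C\int_0^t(t-s)^{-1/2}\norm{u(s)}_\infty ds\le C\alpha(t)$. Jensen's
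inequality now gives
$$
\log\phi(\tau,x)\ge\int_\tau^{t_1}\frac{\alpha(t)}t\,H(t)\,dt-C,\qquad
H(t)=\EE\,(\Div\xi)\Bigl(\frac{x+\sqrt2W_{t-\tau}}{\sqrt t}\Bigr),
$$
where the point $x+\sqrt2W_{t-\tau}$ is taken on the torus. Gaussian integration
by parts in $\R^d$ shows that
$c_0:=\EE\Div\xi(\sqrt2W_1)=\EE[\chi(\sqrt2W_1)|W_1|^2]>0$.

Let $\tau\le|x|^2$. For a large constant $A$, we have $H(t)\ge c_0/2$ when
$A|x|^2\le t\le1/A$. For $t\le A|x|^2$, Markov's inequality gives
$|H(t)|\le C\sqrt t/|x|$, so these times contribute a bounded amount. The same is
true of the times $t\ge1/A$. Hence, for some $r_0>0$,
$$
\phi(\tau,x)\ge C^{-1}\bigl(\log(1/|x|)\bigr)^{c_0/2}
\qquad\text{if }\sqrt\tau\le|x|\le r_0 .
$$
As $\tau\to0$, $\EE\rho(\tau)$ converges weakly to $\rho_0$ in $L^2$. Lower
semicontinuity in \eqref{eq:lower} yields
$\int_{|x|\le r_0}\rho_0^2\,(\log(1/|x|))^{c_0/2}<\infty$. This fails for some
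$\rho_0\in L^2$, which proves (c). \qed

\section{Appendix}\label{sec:app}

We derive \eqref{eq:heat} and \eqref{eq:weight}. On a closed manifold, and for
$t$ in a bounded interval, the heat kernel satisfies \cite{LY,Hsu}
\begin{gather*}
C^{-1}t^{-d/2}e^{-C\dd^2/t}\le p_t(x,z)\le Ct^{-d/2}e^{-\dd^2/(Ct)},\\
|\nabla_x^k\log p_t(x,z)|\le C\bigl(t^{-1/2}+\dd/t\bigr)^k,\qquad k=1,2,
\end{gather*}
where $\dd=\dd(x,z)$.

It follows that, for a large $c$, we have $p_s\le Cp_{cs}$ and
$$
|\nabla p_s(x',z)|\le Cs^{-1/2}p_{cs}(x,z)\qquad\text{if }\dd(x,x')\le\sqrt s .
$$
The first bound gives \eqref{eq:heat} when $\dd(x,y)>\sqrt s$. The second,
integrated along a geodesic, gives it when $\dd(x,y)\le\sqrt s$.

Since $\partial_tp=p\,(\Delta\log p+|\nabla\log p|^2)$, we also have
$$
\sqrt t\,|\nabla p_t|\le C(1+\dd^2/t)^{1/2}p_t,\qquad
t\,|\partial_tp_t|\le C(1+\dd^2/t)\,p_t .
$$
Let $t\ge4^{-J}$, and let $A$ be a large constant. If $\dd^2/t>AJ$, then
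$(1+\dd^2/t)p_t\le C2^{Jd}e^{-AJ/C}\le C$. Treating the case $\dd^2/t\le AJ$
directly, we find that
$$
|\nabla p_t|\le C\sqrt{J/t}\,(1+p_t),\qquad|\partial_tp_t|\le C(J/t)(1+p_t)
$$
everywhere. Integration in $z$ against $\nu$ gives \eqref{eq:weight}.

\end{document}
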